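\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Str}{\operatorname{Str}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\T}{\mathbb{T}_\beta}
\newcommand{\X}{\mathbb{X}}

\begin{document}

\title{The Haldane conjecture for $SU(N)$ Heisenberg chains at large $N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

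\begin{abstract}
We study the $SU(N)$ Heisenberg antiferromagnet whose spins carry, alternately, the $m$-th symmetric representation and its dual. For $N=2$ this is the Heisenberg model of spin $m/2$. For every $m$, and $N$ sufficiently large, we prove that the periodic chain has a unique gapped ground state if $m$ is even, and two dimerized ground states below a gap if $m$ is odd. We find the asymptotic value of the gap. We also prove a gap on the honeycomb and diamond lattices when $m$ is a multiple of the coordination number.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Haldane's prediction that the antiferromagnetic Heisenberg chain is sensitive to the parity of $2S$ \cite{Hal} has guided much of the mathematical work on quantum spin chains. It has a counterpart for every group $SU(N)$. Affleck \cite{Aff} and Read and Sachdev \cite{RS1,RS2} replaced the spin $S$ by the symmetric representation with $m=2S$ boxes. They argued that for large $N$ the chain has a unique gapped ground state when $m$ is even, and that it dimerizes when $m$ is odd. To our knowledge this has remained open for all $m\geq2$ and $N\geq3$. We prove it for every $m$, with $N$ large depending on $m$ (Theorems \ref{thm chain} and \ref{thm dimer}). The even case extends to lattices of higher dimension (Theorem \ref{thm graph}).

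The models are defined in Section \ref{sec model}, and the predictions and known results are reviewed in Section \ref{sec expected}. Our results are stated in Sections \ref{sec result} and \ref{sec lattices}.

Section \ref{sec rep} gives a graphical representation in which valence bonds are independent variables. It leads to a contour model in Section \ref{sec contours}, which is treated by a cluster expansion in Section \ref{sec cluster}. The gap is proved in Section \ref{sec gap} and dimerization in Section \ref{sec dimer}.

\subsection{A family of Heisenberg antiferromagnets}\label{sec model}

Let $G=(V,\cE)$ be a finite connected bipartite graph with sublattices $V_1,V_2$, and let $m_x\geq1$ be integers. The Hilbert space $\cH$ consists of the polynomials in the variables $\xi_x^\alpha$, $x\in V$, $1\leq\alpha\leq N$, that are homogeneous of degree $m_x$ in $\xi_x$ for each $x$. We use the Fock inner product, for which $\partial_x^\alpha=\partial/\partial\xi_x^\alpha$ is the adjoint of multiplication by $\xi_x^\alpha$. The spin operators are
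\[
S_x^{\alpha\alpha'}=\xi_x^\alpha\partial_x^{\alpha'}-\tfrac{m_x}N\delta_{\alpha\alpha'}\quad(x\in V_1),\qquad
S_y^{\alpha\alpha'}=-\xi_y^{\alpha'}\partial_y^{\alpha}+\tfrac{m_y}N\delta_{\alpha\alpha'}\quad(y\in V_2).
\]
Thus the sites of $V_1$ carry $\mathrm{Sym}^{m_x}\mathbb C^N$ and those of $V_2$ carry dual representations. This is the Schwinger boson form of the model \cite{AA}. With $q_{xy}=\sum_\alpha\xi_x^\alpha\xi_y^\alpha$ and $A_{xy}=q_{xy}^*=\sum_\alpha\partial_x^\alpha\partial_y^\alpha$, the Hamiltonian is
\begin{equation}\label{ham}
H=\sum_{xy\in\cE}h_{xy},\qquad
h_{xy}=\frac1N\sum_{\alpha,\alpha'}S_x^{\alpha\alpha'}S_y^{\alpha'\alpha}-\frac{m_xm_y}{N^2}=-\frac1Nq_{xy}A_{xy}.
\end{equation}
For $N=2$ the interaction is $\vec S_x\cdot\vec S_y$ plus a constant. We write $E_0\leq E_1\leq\dots$ for the eigenvalues of $H$, repeated according to multiplicity.

The \emph{periodic chain} is the ring $G=\mathbb Z/L\mathbb Z$, with $L$ even and $m_x=m$ for all $x$. Its Hamiltonian commutes with the unitary $\tau$ that replaces $\xi_x$ by $\xi_{x+1}$, which is a translation combined with charge conjugation.

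\subsection{The expected ground states}\label{sec expected}

The operator $q_e$ creates a singlet, or \emph{valence bond}, on the edge $e$. For large $N$, the operator $-h_e$ approximately counts the number $n_e$ of these bonds. All arrangements with $\sum_{e\ni x}n_e=m_x$ therefore have the same energy at leading order. On the ring there are $m+1$ of them, with $n_e$ alternating between $n$ and $m-n$. The next order adds $\frac1N\sum_en_e^2$ to the energy. This selects $n=m/2$ when $m$ is even, and the two values $n=(m\pm1)/2$ when $m$ is odd. The same alternative arises in the $\mathbb{CP}^{N-1}$ field theory with topological angle $\pi m$. On other lattices, the degeneracy of the phase without N\'eel order is predicted to be periodic in $m$, with period equal to the coordination number \cite{RS1,RS2}.

There are rigorous results on two borders of this family.

For $N=2$, the chain with odd $m$ cannot have a unique gapped ground state \cite{AL}. Affleck, Kennedy, Lieb and Tasaki proved a gap for a modified spin-1 interaction \cite{AKLT}, and this gap is stable \cite{Yar}. The Heisenberg interaction itself is not frustration-free. Its gap for $N=m=2$ was obtained in 2026 by OpenAI, with a computer-assisted proof \cite{OAI}; see \cite{Tas} for consequences in infinite volume. Lu \cite{Lu} sharpened the bound and treated further chains and ladders, and Grover \cite{Gro} extended the method to higher dimensions and to nearly degenerate ground states. Each of these applications rests on a finite computation for the model at hand.

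For $m=1$, the interaction is minus the projection onto the singlet, and the model has a loop representation \cite{AN}. Dimerization was proved for $N\geq17$ in \cite{NU} and for $N\geq3$ in \cite{ADW}. Bj\"ornberg, M\"uhlbacher, Nachtergaele and Ueltschi \cite{BMNU} proved dimerization and a gap for large $N$, in a neighbourhood of this model. Bj\"ornberg and Ryan enlarged that neighbourhood \cite{BR1} and proved exponential decay of spin correlations in all dimensions \cite{BR2}.

\subsection{Our results about the chain}\label{sec result}

\begin{theorem}\label{thm chain}
Let $m\geq1$ and $\eps>0$. There exists $N_0$ such that, for every $N\geq N_0$, the periodic chain satisfies the following for all sufficiently large even $L$.
\begin{itemize}
\item[(a)] If $m$ is even, then $1-\eps\leq E_1-E_0\leq1+\eps$.
\item[(b)] If $m$ is odd, then $E_1-E_0\leq\e^{-L}$ and $1-\eps\leq E_2-E_0\leq1+\eps$.
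\end{itemize}
\end{theorem}

The limiting value $1$ is the energy needed to break one valence bond. For even $m$, the gap implies exponential decay of all truncated correlations, uniformly in $L$ \cite{HK,NS}. For odd $m$, the near degeneracy comes from a broken symmetry.

\begin{theorem}\label{thm dimer}
Let $m$ be odd and $\eps>0$. There exists $N_0$ such that, for every $N\geq N_0$ and all sufficiently large even $L$, the span of the two lowest eigenvectors has an orthonormal basis $\Psi_+,\Psi_-$ with
\[
\langle\Psi_\pm,(h_{x-1,x}-h_{x,x+1})\Psi_\pm\rangle=\pm(-1)^xD_L\quad\text{for all }x,\qquad D_L\geq1-\eps.
\]
The symmetry $\tau$ exchanges $\Psi_+$ and $\Psi_-$ up to phases.
\end{theorem}

Limit points of these states as $L\to\infty$ give two distinct 2-periodic ground states of the infinite chain.

The key idea comes from \cite{BMNU}. For large $N$, everything other than nearest-neighbour singlets is suppressed by powers of $N$, and so it can be organized into contours and controlled by a cluster expansion. We also take from that paper the translation of contour interiors by one site, the counting of contours by an exploration, and the derivation of a gap from the partition function, which goes back to Kennedy and Tasaki \cite{KT}.

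Two difficulties appear when $m\geq2$. First, the correct background is selected only at order $1/N$, by processes that have to be summed exactly before contours are defined. (For the lifting of degeneracies in perturbations of classical models, see \cite{DFFR}.) We do this in an enlarged space, in the spirit of Dyson's boson mapping \cite{Dys}, and we cancel the spurious states with a Koszul complex. Second, a region with the wrong background costs only $1/N$ per unit volume, which is much less than the size $N^{-1/2}$ of the remaining terms. The expansion converges because these terms can only act in groups of at least three (Lemma \ref{lem legs}).

Our $N_0$ grows with $m$ and we have not tried to optimize it. In particular the theorems say nothing about $N=2$.

\subsection{Gap on other lattices}\label{sec lattices}

The girth of a graph is the length of its shortest cycle, and it is infinite for a tree.

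\begin{theorem}\label{thm graph}
Let $k,z\geq1$ be integers and $\eps>0$. There exists $N_0$ such that the following holds for all $N\geq N_0$. If $G$ has degrees at most $z$ and girth $g\geq6$, and if $m_x=k\deg x$ for all $x$, then
\[
E_1-E_0\geq(1-\eps)\min\{1,g/N\}.
\]
\end{theorem}

The bound is uniform in the size of $G$. It applies to the honeycomb lattice with $m=3k$ and to the diamond lattice with $m=4k$, where it confirms the non-degenerate case of the prediction of Read and Sachdev. It also covers open chains with even $m$ whose two end sites carry $m/2$. The square lattice is not covered: there, valence bonds resonate around plaquettes already at order $1/N$.

\section{Graphical representation}\label{sec rep}

We work in one of two settings.
\begin{itemize}
\item[(I)] $G$ and $m_x$ are as in Theorem \ref{thm graph}. This includes the periodic chain with even $m$.
\item[(II)] $G$ is the periodic chain with odd $m$ and $L\geq6$. We then set $k=m/2$, $z=2$ and $g=L$.
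\end{itemize}
In both settings $m_x=k\deg x\leq m:=kz$. We fix $\eps\in(0,\frac1{10}]$ and prove the theorems with $6\eps$ in place of $\eps$. The letter $C$ denotes constants that depend only on $k,z,\eps$. Throughout, $N$ is large depending on these three parameters.

\subsection{Valence bonds as independent variables}

For each edge $e$ we introduce a commuting variable $b_e$ (a \emph{bond}) and an anticommuting variable $\theta_e$ (a \emph{ghost}). Each has degree one at both ends of $e$. The corresponding derivatives are written $\bar b_e$ and $\bar\theta_e$. Let $\cF$ be the finite-dimensional space of polynomials in $\xi,b,\theta$ that have degree $m_x$ at every site $x$. It is graded by the number of ghosts, and $\Str$ denotes the trace with the sign $(-1)^{\text{number of ghosts}}$. Let $\pi:\cF\to\cH$ be the substitution $b_e\mapsto q_e$, $\theta_e\mapsto0$. We set
\[
\zeta_e=b_e-q_e,\qquad \sd=\sum_e\zeta_e\bar\theta_e,\qquad
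\nabla_x^\alpha=\partial_x^\alpha+\sum_{u\sim x}\xi_u^\alpha\,\bar b_{xu},
\]
\[
Y_f=\frac1N\sum_{e:\,e\cap f\neq\emptyset}b_e\bar b_e\bar b_f,\qquad Y=\sum_f\theta_fY_f .
\]
The sum defining $Y_f$ includes $e=f$. The following operator on $\cF$ replaces $-H$:
\begin{equation}\label{def K}
\sK=\frac1N\sum_{xy\in\cE}b_{xy}\sum_\alpha\nabla_x^\alpha\nabla_y^\alpha+(\sd Y+Y\sd).
\end{equation}

\begin{theorem}\label{thm trace}
For all $\beta>0$ we have $\Tr_\cH\e^{-\beta H}=\Str_\cF\e^{\beta\sK}$.
\end{theorem}

\begin{proof}
Use $(\xi,\zeta,\theta)$ as coordinates. We have $\sd^2=0$, and the anticommutator of $\sd$ with $\sum_e\theta_e\,\partial/\partial\zeta_e$ is the total degree in $\zeta$ and $\theta$. The homology of $\sd$ is therefore represented by the polynomials in $\xi$ alone, and $\pi$ identifies it with $\cH$.

The operator $\nabla_x^\alpha$ is the derivative in $\xi_x^\alpha$ at fixed $\zeta$. So the first term of \eqref{def K} commutes with $\sd$ and induces $-H$ on the homology. The second term commutes with $\sd$ and induces zero. Both preserve the grading. Finally, the supertrace of a map that preserves the grading and commutes with $\sd$ equals its supertrace on the homology.
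\end{proof}

A \emph{state} $s$ specifies the number $n_e$ of bonds on each edge, and the set of edges that carry a ghost. It determines
\[
r_x=m_x-\sum_{e\ni x}n_e\geq0,
\]
and also the degree $d_x\leq r_x$ in $\xi_x$. The space $\cF$ is the direct sum, over states, of the \emph{colour spaces} $\mathcal V_s=\bigotimes_x\mathrm{Sym}^{d_x}\mathbb C^N$, which we equip with the Fock norm.

Let $T_{vx}=\sum_\alpha\xi_v^\alpha\partial_x^\alpha$. The following operators are called \emph{moves}.
\begin{itemize}
\item \emph{Creation:} $\frac1Nq_{uv}\,b_{xy}\bar b_{ux}\bar b_{yv}$, for each path $u,x,y,v$ of four distinct sites, taken up to reversal. Since $g\geq6$, the sites $u$ and $v$ are not adjacent.
\item \emph{Annihilation:} $\frac1Nb_{xy}A_{xy}$, for each edge $xy$.
\item \emph{Hop:} $\frac1NT_{vx}\,b_{xy}\bar b_{yv}$, for $x\sim y\sim v$, where $v=x$ is allowed.
\item \emph{Ghost moves:} $\frac1Nb_e\bar b_e\theta_f\bar\theta_f$ and $\frac1Nb_e\bar b_f\theta_f\bar\theta_e$, for $e\cap f\neq\emptyset$.
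\end{itemize}
A move \emph{involves} the sites that appear in its formula, which form a connected set of at most four sites. It changes the state only on edges between these sites, and it maps each colour space into a single colour space.

Let $\chi(n)=(n-k)^2$ in setting (I), and $\chi(n)=(n-k)^2-\frac14$ in setting (II). For integer $n$, either $\chi(n)=0$ or $\chi(n)\geq1$.

\begin{lemma}\label{lem K}
We have $\sK=K_*-U+\sum(\text{moves})$. Here $K_*$ is a constant with $|K_*-\frac12\sum_xm_x|\leq C|V|/N$, and $U$ is the function of the state given by
\begin{equation}\label{def U}
U=\sum_xr_x\Bigl(\frac12+\frac{2m_x-r_x-k-\frac12}N\Bigr)+\frac1N\sum_e\chi(n_e).
\end{equation}
Each move has norm at most $CN^{-1/2}$ on each colour space.
\end{lemma}

\begin{proof}
Moving the derivatives to the right, we find
\[
\sum_\alpha\nabla_x^\alpha\nabla_y^\alpha=N\bar b_{xy}+A_{xy}+\sum_{v\sim y}T_{vx}\bar b_{yv}+\sum_{u\sim x}T_{uy}\bar b_{xu}+\sum_{u\sim x,\,v\sim y}q_{uv}\bar b_{xu}\bar b_{yv}.
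\]
In the last sum, the terms with $u=y$ or $v=x$ contribute $\sum_fq_fY_f$ to $\sK$. The other terms give the creations. Next,
\[
\sd Y+Y\sd=\sum_f\zeta_fY_f+\sum_{e,f}[Y_f,\zeta_e]\,\theta_f\bar\theta_e,
\]
and the double sum is the sum of the ghost moves. Since $q_f+\zeta_f=b_f$, what remains of $\sK$ apart from the moves is
\[
\sum_eb_e\bar b_e+\sum_fb_fY_f=\sum_en_e+\frac1N\Bigl(\sum_x(m_x-r_x)^2-\sum_en_e^2-\sum_en_e\Bigr).
\]
We substitute $n_e^2=(n_e-k)^2+2kn_e-k^2$ and $\sum_en_e=\frac12\sum_x(m_x-r_x)$. This gives $K_*-U$.

For the norms we use the relations
\[
A_{uv}q_{uv}=q_{uv}A_{uv}+N+d_u+d_v,\qquad T_{xv}T_{vx}=T_{vx}T_{xv}+d_x-d_v .
\]
By induction on the degrees, $\|q_{uv}\|^2\leq CN$ and $\|T_{vx}\|\leq C$ on the colour spaces. The same bound as for $q$ holds for its adjoint $A$. The derivatives $\bar b_e$ give factors of at most $m$.
\end{proof}

We call a site \emph{excited} if $r_x>0$. We call it \emph{strained} if $r_x=0$ and $\chi(n_e)>0$ for some edge $e\ni x$. In both cases the site is \emph{bad}, and otherwise it is \emph{good}. The bracket in \eqref{def U} is at least $\frac12(1-\frac1N)$, so
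\begin{equation}\label{U lower}
U\geq\frac13\sum_xr_x+\frac1{2N}\,\#\{\text{strained sites}\}.
\end{equation}
The states with $U=0$ are the \emph{reference states}; let $\nu$ be their number. In setting (I) we have $\nu=1$. The reference state is $n_e=k$, and we label it $+$. In setting (II) we have $\nu=2$. The states labelled $\pm$ are $n_e=k\pm\frac12\sigma_e$, where $\sigma_{x,x+1}=(-1)^x$.

\begin{lemma}\label{lem Delta}
If $U>0$, then $U\geq\Delta:=(1-\frac1N)\min\{1,g/N\}$.
\end{lemma}

\begin{proof}
The sums of $r_x$ over $V_1$ and over $V_2$ are both equal to $k|\cE|-\sum_en_e$. So if one site is excited then two are, and $U\geq1-\frac1N$. If no site is excited, then $\sum_{e\ni x}(n_e-k)=0$ for all $x$. The edges with $\chi(n_e)>0$ then form a nonempty subgraph with no vertex of degree one. It contains a cycle, so $U\geq g/N$.
\end{proof}

\subsection{Paths}

Let $\T$ be the circle of length $\beta$. A \emph{path} $\omega$ consists of a piecewise constant function $s(t)$ from $\T$ to the states, and of finitely many moves placed at distinct times. The state changes only at these times. Each move must be nonzero on the colour space of the preceding state, and map it to that of the following state. The measure $\dd\omega$ is counting measure on $s(0)$ and on the sequence of moves, times Lebesgue measure on the ordered times. We write $\#\omega$ for the number of moves and
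\[
\cU(\omega)=\int_{\T}U(s(t))\,\dd t .
\]
Theorem \ref{thm trace} and the Duhamel expansion give
\begin{equation}\label{paths}
\e^{-\beta K_*}\Tr\e^{-\beta H}=\int\dd\omega\,W(\omega),\qquad
W(\omega)=\pm\,\e^{-\cU(\omega)}\Tr_{\mathcal V_{s(0)}}M_{\#\omega}\cdots M_1 .
\end{equation}
Here the $M_i$ are the maps between colour spaces induced by the moves, with the fermionic signs removed. Their matrix elements in the basis of monomials are nonnegative. The overall sign depends only on the ghosts and their moves, and it is $+$ if there are no ghosts. Since the trace is cyclic and $\dim\mathrm{Sym}^d\mathbb C^N\leq N^d$,
\begin{equation}\label{W bound}
|W(\omega)|\leq(CN^{-1/2})^{\#\omega}\,\e^{-\cU(\omega)}\,N^{\min_t\sum_xr_x(t)} .
\end{equation}

\begin{remark}[Relation to loops]
The bonds $b_e$ stand for the short loops of \cite{BMNU}. The loops of next smallest size, which make four turns, are accounted for by the term of order $1/N$ in $U$. The variables $\xi$ carry the colours of the longer loops. We estimate the sum over these colours by operator norms, so that we never have to count loops.
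\end{remark}

\section{The contour model}\label{sec contours}

\subsection{Contours}

We regard $G$ as a metric graph with edges of length one, and we write $[x]$ for the closed ball of radius $\frac12$ around the site $x$. Space-time is $\X=G\times\T$. In setting (II) it is a torus.

The \emph{support} of a path is the closure of the union of the sets $[x]\times\{t\}$ such that, at time $t$, the site $x$ is bad or is involved in a move. A good site agrees with exactly one reference state, and two adjacent good sites agree with the same one. Each component of the complement of the support therefore carries a label, namely the reference state with which the path agrees there.

\begin{definition}
A connected component of the support is \emph{large} if its projection to $\T$ is onto or if, in setting (II), its projection to the ring is onto. Otherwise it is \emph{small}. A \emph{contour} is a path whose support is a single small component. A \emph{large path} is a path whose support is nonempty and has only large components.
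\end{definition}

In set-theoretic statements we identify a contour with its support. Two simple facts will be used repeatedly. First, by Lemma \ref{lem Delta},
\begin{equation}\label{height}
\cU(\omega)\geq\Delta\times(\text{length of the time projection of the support of }\omega).
\end{equation}
Second, suppose that a component misses some time. Then every site in its spatial projection is involved in one of its moves, because the status of a site changes only at moves that involve it.

In setting (I), each small component $\Gamma$ of a path $\omega$ defines a contour: we keep $\omega$ on $\Gamma$ and put the reference state elsewhere. We can also \emph{erase} $\Gamma$, by putting the reference state on it. We declare all contours to be of type $+$, with empty interior.

In setting (II), a small component $\Gamma$ lies in a rectangle that does not wrap around the torus. The component of $\X\setminus\Gamma$ that contains the outside of this rectangle is the \emph{exterior}, and the other components form the \emph{interior}. Since $\Gamma$ is a connected planar polyhedron, a thin neighbourhood of $\Gamma$ meets each component of $\X\setminus\Gamma$ in a connected set, on which $\omega$ has a single label. Extending this label to the whole component gives a contour $\gamma$ with support $\Gamma$. The \emph{type} of $\gamma$ is the label of its exterior, and $I_\pm(\gamma)$ is the part of its interior with label $\pm$. To erase $\Gamma$ is to fill it and its interior with the exterior label.

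Erasing all small components of $\omega$ leaves a path $\omega_0$, which is either large or constant and equal to a reference state. In this way paths correspond bijectively to families $(\omega_0,\{\gamma_1,\dots,\gamma_j\})$ with disjoint supports and matching labels. The measure $\dd\omega$ becomes $\frac1{j!}\dd\omega_0\,\dd\gamma_1\cdots\dd\gamma_j$.

\begin{lemma}\label{lem factor}
We have $W(\omega)=W(\omega_0)\prod_iW(\gamma_i)$. Every contour satisfies
\[
0\leq W(\gamma)\leq(CN^{-1/2})^{\#\gamma}\e^{-\cU(\gamma)} .
\]
\end{lemma}

\begin{proof}
A contour is in a reference state at some time. The number of ghosts is conserved, so a contour has no ghosts, and its bounds follow from \eqref{W bound}. It also follows that $\omega$ and $\omega_0$ have the same sign in \eqref{paths}.

Share each term $\chi(n_e)/N$ equally between the ends of $e$. Then $U$ is a sum of site terms that vanish at good sites, so $\cU$ is additive over components. Now expand the trace in monomials. This assigns a monomial in $\xi_x$ to each time interval between successive moves involving $x$, and a matrix element to each move. The monomial is trivial unless $x$ is excited, in which case the interval lies in one component of the support. So the sum factorizes over components.
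\end{proof}

\subsection{Legs and excursions}

Let $\omega$ be a path and let $t_0$ be a time at which no move occurs. For each site $x$, cut $\T$ at $t_0$ and at all moves that involve $x$ or a neighbour of $x$. The resulting intervals during which $x$ is bad are the \emph{legs} of $\omega$. Each leg is either excited or strained throughout, and \eqref{U lower} gives
\begin{equation}\label{leg cost}
\cU(\omega)\geq\frac13\sum_{\ell\text{ excited}}|\ell|+\frac1{2N}\sum_{\ell\text{ strained}}|\ell| .
\end{equation}
Let $\cG$ be the multigraph whose vertices are the moves together with an extra vertex $\star$, and whose edges are the legs. Every end of a leg at time $t_0$ is attached to $\star$. An \emph{excursion} is a connected component of the graph obtained from $\cG$ by deleting the strained legs.

\begin{lemma}\label{lem legs}
\begin{itemize}
\item[(a)] The moves and legs in one component of the support form a connected subgraph of $\cG$. It contains $\star$ if and only if the component meets the time $t_0$.
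\item[(b)] An excursion that does not contain $\star$ has at least three moves.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The support is a finite union of closed pieces, one for each move and one for each leg. We check that pieces that touch are connected in $\cG$. Distinct moves do not touch. If a move touches a leg, then it is an end of this leg by construction. Consecutive legs at one site share an end. Finally, suppose that legs at adjacent sites $x$ and $y$ touch. Extend them to maximal closed intervals $J_x,J_y$ of bad times, in the circle cut at $t_0$. These intersect, so an endpoint of one of them, say of $J_x$, lies in $J_y$. This endpoint is either $t_0$ or a move involving $x$. In both cases it is an end of a leg in $J_y$.

(b) Order the times starting from $t_0$. Just before the first move of the excursion, no site within distance one of this move is excited, since its leg would lead to an earlier move or to $\star$. Annihilations, hops and ghost moves all require an excited site. So the first move is a creation. Just after it, the only excited sites within distance one of it are its end sites $u,v$.

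Similarly, no site within distance one of the last move is excited just after it. Creations, hops and ghost moves all leave an excited site. So the last move is an annihilation, on some edge $xy$, and $x,y$ are excited just before it. If these were the only two moves, the legs at $x$ and $y$ would begin at the creation. Then $\{x,y\}=\{u,v\}$, which is impossible because $u$ and $v$ are not adjacent.
\end{proof}

\subsection{Sums over contours}

For any path we set
\[
\overline W(\omega)=N^{-\frac25\#\omega}\,\e^{-\eps\cU(\omega)},\qquad a(\omega)=\#\omega+\eps\,\cU(\omega).
\]
Two paths are \emph{near} each other if their supports contain points that have the same time and are at distance at most one.

\begin{lemma}\label{lem sums}
\begin{itemize}
\item[(a)] For every site $x$,
\[
\int_{\rm contours}\dd\gamma\;\overline W(\gamma)\,(1+\cU(\gamma))\,\one[\text{a move of $\gamma$ involves }x]\leq CN^{-6/5}\beta .
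\]
In particular, $\int_{\rm contours}\dd\gamma\,\overline W(\gamma)\leq CN^{-6/5}\beta|V|$.
\item[(b)] For every path $\omega$,
\[
\int_{\rm contours}\dd\gamma\;\overline W(\gamma)\,\one[\gamma\text{ is near }\omega]\leq a(\omega).
\]
\item[(c)] Let $C_1=24(2m+2)^z$. In setting (II), assume that $\beta\leq L^2$ and that $L$ is larger than an absolute constant. Then
\[
\int_{\rm large\ paths}\dd\omega\;\overline W(\omega)\leq C_1^{|V|}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $\gamma$ have $j$ moves, and choose $t_0$ outside its time projection. By Lemma \ref{lem legs}, the moves form a connected graph with at most $j/3$ excursions. Choose a spanning tree in each excursion, and join these trees by strained legs. We get a spanning tree with $j-1$ legs, of which at most $j/3-1$ are strained. We root it at a move involving $x$.

The moves of $\gamma$ and their times can be recovered from the following data:
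\begin{itemize}
\item the shape of the rooted tree, for which there are at most $4^j$ choices;
\item the root move and, for each leg, its kind, its direction in time and the move at its far end; there are at most $C^j$ choices, since the two ends of a leg are at bounded distance in $G$;
\item the time of the root and the lengths of the legs, which are related to the times of the moves by a change of variables with unit Jacobian.
\end{itemize}
At most $2j$ contours have the same moves at the same times. Indeed, a contour is then determined by an interval between consecutive moves in which it is in a reference state, and by that state.

We use $(1+\cU)\e^{-\eps\cU}\leq C\e^{-\eps\cU/2}$ and \eqref{leg cost}. The integral over the length of an excited leg gives at most $6/\eps$, and that over a strained leg gives at most $4N/\eps$. The total is therefore at most
\[
\beta\sum_{j\geq3}C^jN^{-2j/5}N^{j/3-1}=\frac\beta N\sum_{j\geq3}(CN^{-1/15})^j\leq CN^{-6/5}\beta .
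\]

(b) The support of $\omega$ is a union of at most $8\#\omega$ sets $[x]\times J$, where $J$ is a closed arc or a point, and of some sets $[x]\times\T$. By \eqref{U lower}, these can be chosen with total length at most $2N\cU(\omega)$. A contour $\gamma$ that is near $[x]\times J$ has a move that involves a site within distance two of $x$. By \eqref{height} and $\Delta\geq1/N$, its time projection is an arc of length at most $N\cU(\gamma)$. So the time translates of $\gamma$ that are near $[x]\times J$ have measure at most $|J|+N\cU(\gamma)$.

Averaging over time translations and using (a), we see that the contours near $[x]\times J$ contribute at most $CN^{-6/5}(|J|+N)$. Those near $[x]\times\T$ contribute at most $CN^{-6/5}\beta$. The sum is at most $CN^{-1/5}(\cU(\omega)+\#\omega)\leq a(\omega)$.

(c) A path is determined by its timed moves and by $s(0)$, for which there are at most $(2m+2)^{|\cE|}$ choices. Take $t_0=0$. Suppose that the components that meet time $0$ contain $j$ moves in total. By Lemma \ref{lem legs}, these moves and $\star$ are spanned by a tree with at most $j/3$ strained legs. There are at most $4^{|V|}$ choices for the sites and directions of its legs at $\star$. Encoding the rest as in (a), these components contribute at most
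\[
4^{|V|}\sum_{j\geq0}(CN^{-1/15})^j\leq2\cdot4^{|V|}.
\]
Large components that miss time $0$ exist only in setting (II). Each of them has at least $L/4$ moves, since every site is involved in one. As in (a), the sum over one such component is at most $\beta L\sum_{j\geq L/4}(CN^{-1/15})^j\leq1$. The sum over unordered families of them is then at most $\e$. The product of the three bounds is at most $C_1^{|V|}$.
\end{proof}

\section{Cluster expansion}\label{sec cluster}

\subsection{Setting of the expansion}

We use the criterion of Koteck\'y and Preiss \cite{KP}, in the form given for general measure spaces in \cite[Theorem 1]{Uel}. Let $\mu$ be a positive measure on a space of polymers, with a measurable symmetric relation of incompatibility $\nsim$. Define
\[
\Xi=\sum_{j\geq0}\frac1{j!}\int\dd\mu(\gamma_1)\cdots\dd\mu(\gamma_j)\prod_{i<i'}\bigl(1-\one[\gamma_i\nsim\gamma_{i'}]\bigr).
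\]
Let $\varphi(\gamma_1,\dots,\gamma_j)$ be $1/j!$ times the sum, over connected graphs on $\{1,\dots,j\}$, of the product of $-\one[\gamma_i\nsim\gamma_{i'}]$ over the edges. A sequence with $\varphi\neq0$ is a \emph{cluster}.

\begin{theorem}\label{thm KP}
Suppose that $a\geq0$ satisfies $\int\e^a\dd\mu<\infty$, and that
\[
\int\dd\mu(\gamma')\,\one[\gamma'\nsim\gamma]\,\e^{a(\gamma')}\leq a(\gamma)\qquad\text{for all }\gamma .
\]
Then $\log\Xi=\sum_{j\geq1}\int\varphi\,\dd\mu^{\otimes j}$, and $\sum_{j\geq1}\int|\varphi|\,\dd\mu^{\otimes j}\leq\int\e^a\dd\mu$.
\end{theorem}

\subsection{Contours of one type}

In setting (II) the matching of labels is not a pairwise condition. We remove it by the usual device of Pirogov--Sinai theory \cite{Zah,BI}.

Call an open set $R\subset\X$ \emph{full} if every contour contained in $R$ has its interior in $R$. In setting (I) every open set is full. In setting (II), a connected set that avoids a contour and does not fit in a rectangle lies in the exterior of that contour. It follows that unions of components of the interior of a contour are full. So are unions of components of the complement of the support of a large path, and all translates of these sets.

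Consider a path with only small components. Its \emph{external} contours are those that do not lie in the interior of another one. Their common exterior is connected in setting (II), so they all have the same type. For full $R$, let $Z_\pm(R)$ be the total weight of the paths whose components are all small and contained in $R$, and whose external contours have type $\pm$. The constant path with label $\pm$ is included, and contributes $1$. In setting (I) we put $Z_-=1$. In setting (II), translation by one site preserves the weights and exchanges the labels, so
\begin{equation}\label{shift}
Z_-(R)=Z_+(R+1).
\end{equation}

For a contour $\gamma$ of type $+$, define
\[
\widehat W(\gamma)=W(\gamma)\,\frac{Z_-(I_-(\gamma))}{Z_+(I_-(\gamma))} .
\]
In setting (I) this is just $W(\gamma)$. For open $R$, let $\Xi(R)$ be the polymer partition function of the contours of type $+$ contained in $R$. The measure is $\widehat W(\gamma)\dd\gamma$, and two contours are incompatible if they intersect. We write $\Xi=\Xi(\X)$.

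Fix the external contours of a path and sum over the others. By Lemma \ref{lem factor}, each external contour receives the weight
\[
W(\gamma)Z_+(I_+(\gamma))Z_-(I_-(\gamma))=\widehat W(\gamma)\,Z_+\bigl(I_+(\gamma)\cup I_-(\gamma)\bigr).
\]
We repeat this in the interiors. The width of the contours decreases at each step, so the procedure ends. It gives
\begin{equation}\label{Z Xi}
Z_+(R)=\Xi(R)\qquad\text{for full }R.
\end{equation}

We take $N$ so large that $\e^3CN^{-1/2}\leq N^{-9/20}$, where $C$ is the constant of \eqref{W bound}. By Lemma \ref{lem factor}, every contour then satisfies
\begin{equation}\label{room}
W(\gamma)\,\e^{\#\gamma}\,\e^{2a(\gamma)+(1-3\eps)\cU(\gamma)}\leq\overline W(\gamma).
\end{equation}

\begin{lemma}\label{lem stable}
Every contour $\gamma$ of type $+$ satisfies $\widehat W(\gamma)\leq W(\gamma)\e^{a(\gamma)}$. Moreover, in setting (II), if $R$ is a union of components of the complement of the support of a path $\omega$, then
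\begin{equation}\label{shift cost}
\Xi(R+1)\leq\e^{a(\omega)}\,\Xi(R).
\end{equation}
\end{lemma}

\begin{proof}
There is nothing to prove in setting (I). In setting (II), the weights are nonnegative, so
\[
\Xi(R+1)\leq\Xi(R)\exp\int\dd\gamma'\,\widehat W(\gamma')\,\one[\gamma'\subset R+1,\ \gamma'\not\subset R].
\]
A contour $\gamma'$ in this integral has a point $p\notin R$ with $p-1\in R$. The segment between these two points meets the boundary of $R$, which lies in the support of $\omega$. So $\gamma'$ is near $\omega$. By Lemma \ref{lem sums}(b), the bound \eqref{shift cost} holds provided that $\widehat W\leq\overline W$ for all contours in $R+1$.

We now prove the first claim by induction on the width of $\gamma$. Contours in $I_-(\gamma)+1$ are strictly narrower than $\gamma$. So they satisfy $\widehat W\leq W\e^a\leq\overline W$, by the induction hypothesis and \eqref{room}. Hence \eqref{shift cost} holds with $\omega=\gamma$ and $R=I_-(\gamma)$. Together with \eqref{shift} and \eqref{Z Xi}, this is the claim for $\gamma$. It follows that $\widehat W\leq\overline W$ for all contours, and this gives \eqref{shift cost} in general.
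\end{proof}

\subsection{Expansion of the partition function}

Let $\kappa=(1-3\eps)\Delta$.

\begin{lemma}\label{lem phi}
There exists $\phi\in[0,CN^{-6/5}|V|]$, independent of $\beta$, such that for all $\beta>0$,
\[
|\log\Xi-\beta\phi|\leq2\beta|V|\e^{-\kappa\beta}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem stable}, \eqref{room} and Lemma \ref{lem sums}, Theorem \ref{thm KP} applies to the measure $\widehat W\e^{(1-3\eps)\cU}\dd\gamma$, and we have $\int\widehat W\e^{(1-3\eps)\cU+a}\dd\gamma\leq\beta|V|$. It also applies to the smaller measure $\widehat W\dd\gamma$, which gives the expansion of $\log\Xi$.

The time projection of a cluster is an arc or the whole circle; call its length the \emph{height}. By \eqref{height}, a cluster of height at least $t$ satisfies $(1-3\eps)\sum_i\cU(\gamma_i)\geq\kappa t$. These clusters therefore contribute at most $\beta|V|\e^{-\kappa t}$ to $\log\Xi$, in absolute value.

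Now let $\beta<\beta'$. Up to time translation, the clusters of height less than $\beta$ are the same for the two circles. They have the same weights, since $\widehat W(\gamma)$ depends only on $\gamma$ and on contours that fit in the rectangle spanned by $\gamma$. Their contributions per unit time are thus equal, and
\[
\bigl|\tfrac1\beta\log\Xi_\beta-\tfrac1{\beta'}\log\Xi_{\beta'}\bigr|\leq2|V|\e^{-\kappa\beta}.
\]
We let $\beta'\to\infty$ and call the limit $\phi$. Its bounds follow from $1\leq\Xi\leq\exp\int\overline W\dd\gamma$ and Lemma \ref{lem sums}(a).
\end{proof}

We set $E_*=-K_*-\phi$, so that
\begin{equation}\label{E star}
\Bigl|E_*+\frac12\sum_xm_x\Bigr|\leq C|V|/N .
\end{equation}

\begin{proposition}\label{prop Z}
Let $\beta\geq3\eps^{-1}\log N$. In setting (II), assume also that $\beta\leq L^2$ and that $L$ is large. Then
\[
\Tr\e^{-\beta(H-E_*)}=(\nu+\eta_1)\,\e^{\eta_2},
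\]
where $|\eta_2|\leq2\beta|V|\e^{-\kappa\beta}$ and
\[
|\eta_1|\leq\begin{cases}C_1^{|V|}\e^{-\kappa\beta}&\text{in setting (I)},\\ C_1^L\bigl(\e^{-\kappa\beta}+N^{-L/80}\bigr)&\text{in setting (II)}.\end{cases}
\]
\end{proposition}

\begin{proof}
The paths without large components contribute $\nu\,\Xi$ to \eqref{paths}. For a large path $\omega$, let $R_\pm$ be the part of the complement of its support that has label $\pm$. Summing over the small components gives
\[
\e^{-\beta K_*}\Tr\e^{-\beta H}=\nu\,\Xi+\int_{\rm large\ paths}\dd\omega\,W(\omega)\,Z_+(R_+)Z_-(R_-).
\]
By \eqref{shift}, \eqref{Z Xi} and \eqref{shift cost}, and since $R_+$ and $R_-$ are disjoint,
\[
Z_+(R_+)Z_-(R_-)\leq\e^{a(\omega)}\,\Xi(R_+)\,\Xi(R_-)\leq\e^{a(\omega)}\,\Xi .
\]
By \eqref{U lower} we have $\min_t\sum_xr_x(t)\leq3\cU(\omega)/\beta$. So the last factor in \eqref{W bound} is at most $\e^{\eps\cU(\omega)}$, and
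\[
|W(\omega)|\,\e^{a(\omega)}\leq\overline W(\omega)\,N^{-\#\omega/20}\,\e^{-(1-3\eps)\cU(\omega)} .
\]
If the support of $\omega$ meets all times, then $(1-3\eps)\cU(\omega)\geq\kappa\beta$ by \eqref{height}. Otherwise we are in setting (II), and $\#\omega\geq L/4$. The bound on $\eta_1$ now follows from Lemma \ref{lem sums}(c). The bound on $\eta_2=\log\Xi-\beta\phi$ is Lemma \ref{lem phi}.
\end{proof}

\section{Proof of the spectral gap}\label{sec gap}

We assume that $N\geq1/\eps$, so that $\kappa\geq(1-4\eps)\min\{1,g/N\}$.

\begin{proof}[Proof of Theorem \ref{thm graph}]
Fix $G$ and let $\beta\to\infty$ in Proposition \ref{prop Z}. We get
\[
\sum_i\e^{-\beta(E_i-E_*)}=1+O(\beta\e^{-\kappa\beta}).
\]
It follows that $E_0=E_*$, that this eigenvalue is simple, and that $E_1-E_0\geq\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm chain}]
Let $L\geq N$, so that $\kappa\geq1-4\eps$. The lower bound in (a) is a case of Theorem \ref{thm graph}.

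\emph{Lower bound and splitting in (b).} Tunnelling between the two reference states prevents us from taking $\beta\to\infty$. We use instead three values of $\beta$ proportional to $L$, in a variant of the purity argument of \cite{OAI}.

Let $\lambda=\eps^{-1}\log(2C_1)$, which is larger than $8$, and take $N\geq\e^{80\lambda}$. Set
\[
\beta=\lambda L,\qquad p_i=\e^{-\beta(E_i-E_*)},\qquad\eta=\tfrac1{16}\e^{-(1-5\eps)\beta}.
\]
Then $C_1^L=2^{-L}\e^{\eps\beta}$ and $N^{-L/80}\leq\e^{-\beta}$. For large $L$, Proposition \ref{prop Z} at $\beta$, $2\beta$ and $3\beta$ gives
\[
\Bigl|\sum_ip_i^j-2\Bigr|\leq\eta\qquad(j=1,2,3).
\]
Hence $\sum_ip_i(1-p_i)^2\leq4\eta$. The $p_i$ that are at most $\frac12$ therefore sum to at most $16\eta$, and each of the others is within $\sqrt{8\eta}$ of $1$. Since $|\sum_ip_i-2|\leq\eta$, there are exactly two of the latter. We conclude that
\begin{equation}\label{two levels}
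|E_0-E_*|\leq\e^{-2L},\qquad|E_1-E_*|\leq\e^{-2L},\qquad E_2-E_*\geq1-5\eps .
\end{equation}

\emph{Upper bounds in (a) and (b).} We use a single-mode estimate. The span of the $\nu$ lowest eigenvectors is invariant under $SU(N)$ and has dimension less than $N$, so it consists of singlets. Let $\Psi$ be a normalized ground state. The vectors $S_x^{\alpha\alpha'}\Psi$ lie in copies of the adjoint representation, so they are orthogonal to this span. The value of the Casimir operator gives
\[
\sum_{x,\alpha,\alpha'}\|S_x^{\alpha\alpha'}\Psi\|^2=L\bigl(m(N+m-1)-m^2/N\bigr)\geq Lm(N-1).
\]
For any linear combination $B$ of the spin operators at $x$, we have $\sum_{\alpha,\alpha'}[S_x^{\alpha'\alpha},[S_x^{\alpha\alpha'},B]]=2NB$. Therefore
\begin{align*}
\sum_{x,\alpha,\alpha'}\langle S_x^{\alpha\alpha'}\Psi,(H-E_0)S_x^{\alpha\alpha'}\Psi\rangle
&=\frac12\sum_{x,\alpha,\alpha'}\langle\Psi,[S_x^{\alpha'\alpha},[H,S_x^{\alpha\alpha'}]]\Psi\rangle\\
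&=-2N\bigl(E_0+Lm^2/N^2\bigr).
\end{align*}
By \eqref{E star} we have $-E_0\leq Lm/2+CL/N$. The variational principle now gives $E_\nu-E_0\leq1+C/N$.
\end{proof}

\section{Proof of dimerization}\label{sec dimer}

We work in setting (II), with $L\geq N$. Consider the staggered operator and the perturbed Hamiltonian
\[
X=-\sum_e\sigma_eh_e,\qquad H_\delta=H-\delta X=\sum_e(1+\delta\sigma_e)h_e .
\]
Let $E_0(\delta)$ be the lowest eigenvalue of $H_\delta$. We first show that it decreases linearly in $\delta$.

\begin{lemma}\label{lem cusp}
For $0<\delta\leq\frac12$ we have $E_0(\delta)\leq E_*-\delta L(\frac12-C/N)$.
\end{lemma}

\begin{proof}
On the subspace $\cF_0\subset\cF$ without ghosts, define
\[
\sK_\delta=\frac1N\sum_{e=xy}(1+\delta\sigma_e)\,b_e\Bigl(\sum_\alpha\nabla_x^\alpha\nabla_y^\alpha+\sum_{f:\,f\cap e\neq\emptyset}\zeta_f\bar b_e\bar b_f\Bigr).
\]
For $\delta=0$ this is the restriction of $\sK$, and in general $\pi\sK_\delta=-H_\delta\pi$. By the computation in Lemma \ref{lem K}, the operator $\sK_\delta$ has nonnegative matrix elements in the basis of monomials. Its spectral radius is thus an eigenvalue, with a nonnegative eigenvector. The map $\pi$ does not annihilate this vector, so the spectral radius is at most $-E_0(\delta)$. Hence
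\begin{equation}\label{PF}
\Tr_{\cF_0}\e^{\beta\sK_\delta}\leq\e^{-\beta E_0(\delta)}\dim\cF_0 .
\end{equation}

We expand the left side in paths as in \eqref{paths}. The weights $W_\delta$ are nonnegative. Comparing the diagonal terms and the moves of $\sK_\delta$ with those of $\sK$, we get
\[
W_\delta(\omega)\geq W(\omega)\exp\Bigl\{\delta\int_{\T}\sum_e\sigma_en_e(t)\,\dd t-C\delta\beta L/N-2\delta\,\#\omega\Bigr\}.
\]
We keep only the paths counted in $Z_+(\X)=\Xi$. Let $\mathbb E$ be the expectation for the probability measure $W\dd\omega/\Xi$ on these paths. By Jensen's inequality,
\begin{equation}\label{Jensen}
\log\Tr_{\cF_0}\e^{\beta\sK_\delta}\geq\beta K_*+\log\Xi+\delta\,\mathbb E\int_{\T}\sum_e\sigma_en_e\,\dd t-C\delta\beta L/N-2\delta\,\mathbb E\#\omega .
\end{equation}

We first bound $\mathbb E\#\omega$. Thanks to the factor $\e^{\#\gamma}$ in \eqref{room}, both \eqref{Z Xi} and Lemma \ref{lem stable} remain valid when $W$ is replaced by $W\e^{\#}$. The resulting partition function is at most $\exp\int\overline W\dd\gamma$. Since $\Xi\geq1$, we obtain
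\[
\mathbb E\#\omega\leq\log\mathbb E\,\e^{\#\omega}\leq CN^{-6/5}\beta L .
\]

Next, $n_e(t)=k+\frac12\sigma_e$ whenever the midpoint of $e$ lies, at time $t$, in the common exterior of the external contours. If this held everywhere, we would have $\sum_e\sigma_en_e=L/2$. A contour $\gamma$ and its interior meet at most $4\#\gamma+1$ edges, during a time at most $\cU(\gamma)/\Delta\leq2\cU(\gamma)$. So an external contour changes $\int\sum_e\sigma_en_e\,\dd t$ by at most $C\e^{a(\gamma)}$.

By the derivation of \eqref{Z Xi}, the external contours have the same law as the external contours of the polymer model. In that model the density of $\gamma$ is at most $\widehat W(\gamma)$, because the weights are nonnegative. Using $\widehat W\e^a\leq\overline W$ and Lemma \ref{lem sums}(a), we find
\[
\mathbb E\int_{\T}\sum_e\sigma_en_e\,\dd t\geq\tfrac12\beta L-CN^{-6/5}\beta L .
\]
We insert these bounds in \eqref{Jensen}, combine with \eqref{PF}, and divide by $\beta$. The claim follows as $\beta\to\infty$, by Lemma \ref{lem phi}.
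\end{proof}

\begin{proof}[Proof of Theorem \ref{thm dimer}]
Let $P$ be the projection onto the two lowest eigenvectors of $H$. By \eqref{two levels} we have $H-E_0\geq\frac14(1-P)$. The norm bound in the proof of Lemma \ref{lem K} gives $\|X\|\leq CL$. For a unit vector $\psi$ with $\|(1-P)\psi\|=t$,
\[
\langle\psi,(H_\delta-E_0)\psi\rangle\geq\tfrac14t^2-\delta\|PXP\|-3\delta\|X\|t\geq-\delta\|PXP\|-C\delta^2L^2 .
\]
We take $\delta=L^{-2}$ and compare with Lemma \ref{lem cusp}, using $|E_0-E_*|\leq\e^{-2L}$ and $L\geq N$. The result is
\[
\|PXP\|\geq L\bigl(\tfrac12-C/N\bigr).
\]

The unitary $\tau$ commutes with $P$ and anticommutes with $X$. On the two-dimensional range of $P$, the operator $PXP$ therefore has the eigenvalues $\pm\|PXP\|$. Its normalized eigenvectors $\Psi_\pm$ are exchanged by $\tau$ up to phases. In particular $\langle\Psi_\pm,h_{x,x+1}\Psi_\pm\rangle$ is 2-periodic in $x$, and so
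\[
\langle\Psi_\pm,(h_{x-1,x}-h_{x,x+1})\Psi_\pm\rangle=(-1)^x\,\frac2L\langle\Psi_\pm,X\Psi_\pm\rangle=\pm(-1)^x\,\frac2L\|PXP\| .
\]
This is the claim, with $D_L=\frac2L\|PXP\|\geq1-C/N$.
\end{proof}

\end{document}
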